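\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OP}{\mathbb{OP}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ahat}{\widehat{\mathfrak{A}}}

\begin{document}
\title[Positive Ricci curvature and thickenings]{Positive Ricci curvature on boundaries of thickenings and applications}
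\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that positive Ricci curvature places no restriction on the homotopy type of a simply connected manifold below the middle dimension: every finite simply connected complex of dimension $k\geq4$ is, up to homotopy, the $k$-skeleton of a closed manifold of positive Ricci curvature in each dimension $d\geq 2k+1$. Rationally, one fixed sphere factor removes all restrictions: for every closed simply connected manifold $M$, the product $M\times\s^{6}$ has the rational homotopy type of a closed manifold of positive Ricci curvature. As applications of the method, we show that the homotopy types of complete simply connected manifolds of positive Ricci curvature are exactly those of countable, finite-dimensional, simply connected complexes; and we obtain Ricci-positive fibres of bundles over spheres with non-vanishing $\Ahat$-genus. The main tool is a local construction which removes handles of index at least three from a manifold with boundary while preserving positive weighted Ricci curvature.
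\end{abstract}

\keywords{Positive Ricci curvature, thickenings, surgery, weighted Ricci curvature, rational homotopy type, spaces of metrics}
\subjclass[2020]{Primary 53C20, 53C21; Secondary 57R65, 55P62, 58D17}
\maketitle

\section{Introduction}

A basic problem in Riemannian geometry is to decide which simply connected manifolds carry a metric of positive Ricci curvature. For positive scalar curvature the answer is known in dimensions at least five, by Gromov--Lawson \cite{GL80} and Stolz \cite{Sto92}. In particular, the boundary of a regular neighbourhood of any finite complex of codimension at least three has such a metric \cite{Car88}, so the homotopy type in low degrees is arbitrary. For non-negative sectional curvature, by contrast, the Betti numbers are bounded in each dimension \cite{Gro81}.

Sha and Yang \cite{SY89,SY91} showed that there is no such bound for positive Ricci curvature. Further examples come from bundles \cite{Nas79}, connected sums \cite{Per97,Bur19}, and plumbings \cite{Wra98,CW17,Rei23}, and it is now known that Ricci-positive manifolds generate the kernel of the $\Ahat$-genus in rational spin bordism \cite{HH26}. These constructions give rather special homotopy types. The known surgery theorems need a particular metric near the surgery sphere, and so they do not allow a cell to be attached along an arbitrary map.

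The shortage of examples also limits the study of spaces of metrics. Mandal and Sarkar \cite{MS26} computed the smooth structure sets of the thickenings $\OP^{2}\times\D^{k}$ for $4\mid k$. Following Krannich, Kupers and Randal-Williams \cite{KKR21}, they used them to find elements of infinite order in the homotopy groups of the space $\mathcal{R}^{\Ric>0}(\OP^{2})$ of Ricci-positive metrics. By Frenck \cite{Fre}, the topological part of this argument works for any simply connected spin manifold of large dimension with a non-zero rational Pontryagin class. What is missing in general is the existence of a single Ricci-positive metric.

In this article we construct such metrics on boundaries of thickenings of arbitrary simply connected complexes, in dimensions which do not depend on how complicated the complex is. By a \emph{domain} we mean a compact connected smooth submanifold of codimension zero. We write $D(\xi)$ for the disc bundle of a vector bundle $\xi$, with corners rounded.

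\begin{theorem}\label{thm:main}
Let $m\geq6$, and let $Y\subset\s^{m}$ be a domain all of whose boundary components are simply connected. For every vector bundle $\xi$ of rank at least $3$ over $Y$, the closed manifold $\partial D(\xi)$ admits a metric of positive Ricci curvature.
\end{theorem}

For instance, $H\times\s^{3}$ has positive Ricci curvature for every closed simply connected hypersurface $H\subset\R^{m}$, $m\geq 6$. Taking $Y$ to be a thickening of a complex gives the following.

\begin{theorem}\label{thm:skeleton}
Let $K$ be a finite simply connected complex of dimension at most $k$, where $k\geq4$. For every $d\geq2k+1$ there are a closed $d$-manifold $X$ of positive Ricci curvature and a $(d-k)$-connected map $X\to K$. If $d\geq3k-2$, the stable tangent bundle of $X$ may be taken to be the pullback of any given stable vector bundle over $K$.
\end{theorem}

The map $X\to K$ has a homotopy section, and $X$ is obtained from $K$, up to homotopy, by attaching cells of dimension greater than $k$. Thus all cup products, cohomology operations and Postnikov invariants which occur in simply connected finite $k$-complexes already occur in Ricci-positive manifolds of dimension $2k+1$.

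\begin{corollary}\label{cor:bundles}
Let $M$ be a closed simply connected manifold of dimension $n\geq4$. For $N\geq2n-1$, the total space of every linear $\s^{N}$-bundle over $M$ admits a metric of positive Ricci curvature.
\end{corollary}

Up to rational homotopy, the dimension of the sphere can be chosen independently of $n$.

\begin{theorem}\label{thm:rational}
Let $M$ be a closed simply connected manifold, and let $N\geq6$, or $N\geq5$ if $\dim M$ is odd. There are a closed simply connected manifold $X$ of positive Ricci curvature and a rational homotopy equivalence $X\to M\times\s^{N}$.
\end{theorem}

\begin{remark}
Simple connectivity cannot be replaced by finiteness of the fundamental group in Theorem~\ref{thm:skeleton} or Corollary~\ref{cor:bundles}. Indeed, the fundamental group of a closed Ricci-positive $d$-manifold is generated by at most $C(d)$ elements \cite{KW}. We do not decide whether every simply connected manifold of positive scalar curvature has a metric of positive Ricci curvature; all our closed examples bound disc bundles.
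\end{remark}

One may ask the same question for complete open manifolds. These can have infinite topological type \cite{SY89,Men00}, and even infinitely generated fundamental group \cite{BNS25}. Since our construction is local and uses a fixed number of extra dimensions, it can be repeated infinitely often. This determines all the simply connected homotopy types which occur.

\begin{theorem}\label{thm:open}
Let $K$ be a countable simply connected CW complex of dimension at most $k$, where $k\geq3$. For every $d\geq2k+4$, the complex $K$ is homotopy equivalent to a complete $d$-manifold of positive Ricci curvature.
\end{theorem}

Conversely, every manifold has the homotopy type of a countable finite-dimensional complex. As an example, every countable abelian group, such as $\Q$, is the second homotopy group of a complete simply connected Ricci-positive $10$-manifold. The consequences for spaces of metrics are given in Corollary~\ref{cor:metrics}.

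The proof of Theorem~\ref{thm:main} reverses the usual order of construction. Rather than building $Y$ by attaching handles, we start from the round sphere and remove the handles of $\s^{m}\setminus Y$ one at a time. We carry along a metric and a positive function, which is the radius of a very small $2$-sphere over each point. Letting this radius decay towards the cocore of a handle produces Ricci curvature of order $r^{-2}$ at distance $r$. We use part of it to expand the cocore, which makes its own curvature negligible, and part of it to turn the boundary of a thin tube from concave to convex. No special form of the metric near the cocore is needed, and the same $2$-sphere serves for all handles.

Several ingredients have predecessors. When the cocore is a point, the removal is a form of the surgery of Sha--Yang \cite{SY91} and Wraith \cite{Wra98}. A small sphere whose radius decays like a small power of $r$ was used by Hupp, Naber and Wang \cite{HNW} to insert topology at points. Slowly varying cones appear in Colding--Naber \cite{CN13}. The relation between weighted Ricci curvature and warped products is discussed by Lott \cite{Lot03}, and surgery for weighted curvature was studied by Reiser and Tripaldi \cite{RT}. What is added here is the removal of cocores of positive dimension which meet the boundary, in a form that can be iterated.

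\subsection*{Organization}
Section~\ref{sec:prelim} introduces admissible structures and turns them into metrics of positive Ricci curvature. Section~\ref{sec:removal} contains the removal of a handle. Theorems~\ref{thm:main}, \ref{thm:skeleton} and~\ref{thm:rational} and Corollary~\ref{cor:bundles} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:applications} treats open manifolds and spaces of metrics. Appendix~\ref{sec:appendix} proves the embedding lemma needed for Theorem~\ref{thm:rational}.

\section{Weighted preliminaries and admissible structures}\label{sec:prelim}

This section defines the structure which is preserved when a handle is removed. We first describe two deformations near the boundary (Lemma~\ref{lem:boundary}), and then pass from $Y$ to $\partial D(\xi)$ (Proposition~\ref{prop:closing}).

For a Riemannian metric $g$ and a smooth function $f>0$, put
\[
\Ric_{f}(g):=\Ric(g)-2\,\frac{\Hess_{g}f}{f}.
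\]
As a bilinear form, this is unchanged when $g$ and $f$ are multiplied by positive constants. We choose the sign of the second fundamental form $\II$ of a boundary so that it is positive for a Euclidean ball. \emph{Strictly convex} means $\II>0$.

\begin{definition}
An \emph{admissible structure} on a manifold $Y$, possibly with boundary, is a pair $(g,f)$ such that $\Ric_{f}(g)>0$ and $\partial Y$ is totally geodesic.
\end{definition}

No boundary condition is imposed on $f$. Near $\partial Y$ we write $g=ds^{2}+g_{s}$, where $s$ is the distance to the boundary, so that $\II=-\frac12\partial_{s}g_{s}|_{s=0}$. An admissible structure is \emph{prepared} at a point of $\partial Y$ if $\Ric(g)>0$ and $\partial_{s}^{2}g_{s}<0$ at that point.

\subsection{Deformations near the boundary}
The following lemma is a weighted and localized version of familiar deformations; compare \cite{Per97,BH23}.

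\begin{lemma}\label{lem:boundary}
Suppose that $\Ric_{f}(g)>0$ on $Y$.
\begin{enumerate}
\item[(a)] Assume that $\II$ has compact support and is, at each point, either zero or positive definite. Then $g$ can be changed in an arbitrarily small neighbourhood of the support of $\II$ so that $(g,f)$ becomes admissible.
\item[(b)] Assume that $(g,f)$ is admissible, and let $A\subset\partial Y$ be compact. Then $g$ can be changed in an arbitrarily small neighbourhood of $A$ so that $(g,f)$ stays admissible, is prepared along $A$, and stays prepared wherever it was prepared before.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a compactly supported symmetric tensor $B\geq0$ on $\partial Y$ and a small $\delta>0$. Let $\psi(s)$ be supported in $[0,\delta)$, with $|\psi'|\leq1$ and $|\psi|$ small. The formulas for the curvature of $ds^{2}+g_{s}$ give
\begin{equation}\label{eq:collar}
\Ric_{f}(g+2\psi B)=\Ric_{f}(g)-\psi''\bigl(B+(\operatorname{tr}B)\,ds^{2}\bigr)
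+O\bigl(|\psi'|(|B|+|\nabla B|)+|\psi|\bigr).
\end{equation}
Here the trace is taken in the new metric, and the implied constant does not depend on $\psi$. Let $\kappa>0$ be a lower bound for $\Ric_{f}(g)$ on the compact region concerned.

For (a), take $B=\II$. Given $\eta>0$, choose $\psi$ with $\psi(0)=0$, $\psi'(0)=1$, $|\psi|\leq\eta$ and $\psi''\leq\eta$, and with $\psi''\leq-1/\eta$ wherever $|\psi'|\geq\eta$. To obtain it, let a concave function become constant after a very short interval, and multiply by a fixed cut-off function. The boundary is totally geodesic for $g+2\psi B$.

Since $B\geq0$, the derivative $\nabla B$ vanishes on the zero set of $B$. Hence this set has an open neighbourhood, independent of $\eta$, over which the error in \eqref{eq:collar} is at most $\kappa/2+O(\eta)$. The middle term is everywhere at least $-O(\eta)$, so positivity holds over this neighbourhood for small $\eta$. Outside it, $B$ is uniformly positive definite. There, either $|\psi'|\leq\eta$ and the error is $O(\eta)$, or the middle term is at least a positive multiple of $1/\eta$ and the error is bounded. This proves (a).

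For (b), take $B=\chi\, g|_{\partial Y}$, where $\chi\geq0$ is supported near $A$ and large on $A$. Choose $\psi$ in the same way, but with $\psi(0)=\psi'(0)=0$, $\psi''(0)=-1$, $\psi''\leq\eta$ and $|\psi|,|\psi'|\leq\eta$. For small $\eta$ the structure stays admissible by \eqref{eq:collar}. Along the boundary, $\partial_{s}^{2}g_{s}$ decreases by $2B$ and $\Ric(g)$ increases by $B+(\operatorname{tr}B)ds^{2}$. This proves (b).
\end{proof}

\subsection{From admissible structures to positive Ricci curvature}
The manifold $\partial D(\xi)$ is obtained from the sphere bundle of $\xi$ by collapsing each fibre over $\partial Y$ to a point. We give the fibres a small radius which vanishes at the boundary.

\begin{proposition}\label{prop:closing}
Let $Y$ be a compact manifold with an admissible structure, and let $\xi$ be a vector bundle of rank $N+1\geq3$ over $Y$. Then $\partial D(\xi)$ admits a metric of positive Ricci curvature.
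\end{proposition}

\begin{proof}
By Lemma~\ref{lem:boundary}(b) we may assume that $(g,f)$ is prepared along $\partial Y$. Put $v=\varepsilon f^{2/N}$, where $\varepsilon>0$ is small. As $N\geq2$,
\[
N\frac{\Hess v}{v}=2\Hess\log f+\frac4N\,(d\log f)^{2}\leq2\,\frac{\Hess f}{f}.
\]
Moreover $\Hess s=\frac12\partial_{s}g_{s}$. Hence there are a collar of $\partial Y$ and a constant $\kappa>0$, independent of $\varepsilon$, such that
\begin{equation}\label{eq:margins}
\Ric(g)-N\frac{\Hess v}{v}\geq\kappa g,\qquad
\Ric(g)-N\frac{\Hess s}{s}\geq\kappa g,\qquad
-\frac{\Delta s}{s}\geq\kappa.
\end{equation}
The first inequality holds on $Y$, and the other two hold on the collar.

Choose a smooth concave function $\rho$ with $\rho(t)=t$ for $t\leq\frac12$ and $\rho(t)=1$ for $t\geq2$. Set $t=s/v$ and $F=v\rho(t)$. For small $\varepsilon$ we have $F=v$ outside the collar. Choose a metric connection on $\xi$ which is pulled back from $\partial Y$ on the collar, and let $\Omega$ be its curvature. Give the sphere bundle the connection metric with base $g$ and round fibres of radius $F$. For horizontal and vertical unit vectors $V$ and $W$, O'Neill's formulas \cite[Chapter~9]{Bes87} give
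\begin{align*}
\Ric(V,V)&=\Bigl(\Ric(g)-N\frac{\Hess F}{F}\Bigr)(V,V)+O(F^{2}),\\
\Ric(W,W)&=(N-1)\frac{1-|\nabla F|^{2}}{F^{2}}-\frac{\Delta F}{F}+O(F^{2}),\\
\Ric(V,W)&=O\bigl(F+|\Omega(\nabla F,\cdot)|\bigr).
\end{align*}
We have $F\leq v$ and $dF=\rho'\,ds+(\rho-t\rho')\,dv$. Since $\Omega(\nabla s,\cdot)=0$ on the collar, all three error terms are $O(\varepsilon)$.

Put $\lambda=t\rho'/\rho\in[0,1]$. From $\Hess F=\rho'\Hess s+(\rho-t\rho')\Hess v+v\rho''dt^{2}$ we obtain
\begin{equation}\label{eq:convex}
\frac{\Hess F}{F}\leq\lambda\frac{\Hess s}{s}+(1-\lambda)\frac{\Hess v}{v}.
\end{equation}
By \eqref{eq:margins}, the main term of $\Ric(V,V)$ is therefore at least $\kappa$.

Next, $0\leq\rho-t\rho'\leq2(1-\rho')$, and hence $1-\lambda\leq4(1-\rho')$. Once $|\nabla v|\leq\frac14$, this gives
\[
1-|\nabla F|^{2}\geq\tfrac12(1-\rho')\geq\tfrac18(1-\lambda).
\]
By the trace of \eqref{eq:convex}, the main term of $\Ric(W,W)$ is at least
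\[
\lambda\kappa+(1-\lambda)\Bigl(\frac{1}{8v^{2}}-\frac{\Delta v}{v}\Bigr),
\]
which is at least $\kappa$ for small $\varepsilon$. Thus $\Ric\geq\kappa/2$ where $s>0$.

Near $s=0$ we have $F=s$. There the metric is the connection metric on the total space of $\xi|_{\partial Y}$, with Euclidean fibres and with horizontal part $g_{|y|}$ at a vector $y$. It is of class $C^{2}$ because $\partial_{s}g_{s}|_{s=0}=0$. We have obtained a $C^{2}$ metric on $\partial D(\xi)$ with $\Ric\geq\kappa/2$, and a smooth $C^{2}$-approximation finishes the proof.
\end{proof}

\begin{remark}\label{rem:local}
The estimates above are pointwise. Suppose that $Y$ is non-compact, that $(g,f)$ is prepared along all of $\partial Y$, and that $\xi$ is the product bundle of rank $3$. For each compact $Q\subset Y$ there is then a threshold, depending only on $(g,f)$ near $Q$, such that $g+F^{2}g_{\s^{2}}$ is a $C^{2}$ metric of positive Ricci curvature over $Q$ for all $\varepsilon$ below the threshold.
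\end{remark}

\section{Removing a handle}\label{sec:removal}

In this section we prove that admissibility survives the removal of a handle of index at least three (Proposition~\ref{prop:removal}). We construct a model near the cocore, and then insert it into an arbitrary admissible structure.

\subsection{The model neck}
Let $Z$ be a compact $p$-manifold with a metric $g_{Z}$ and a positive function $f_{0}$. Let $c\geq3$, put $m=p+c$, and write $g_{S}$ for the unit round metric on $\s^{c-1}$. For a constant $\gamma>0$ and positive functions $h(r)$ and $w(r)$, consider
\[
\widehat g=dr^{2}+h^{2}g_{S}+r^{-2\gamma}g_{Z},\qquad\widehat f=wf_{0}.
\]
Let a dot denote $r\frac{d}{dr}$, and put
\[
\beta=\dot h/h,\qquad\alpha=\dot w/w,\qquad\mu=(c-1)\beta+2\alpha-p\gamma.
\]
The curvature formulas for warped products give
\begin{equation}\label{eq:model}
\begin{split}
\Ric_{\widehat f}(\widehat g)={}&r^{-2}\bigl(P_{r}\,dr^{2}+P_{S}\,h^{2}g_{S}+P_{Z}\,r^{-2\gamma}g_{Z}\bigr)+\Ric_{f_{0}}(g_{Z})\\
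&-2(\alpha+\gamma)r^{-1}\bigl(dr\otimes d\log f_{0}+d\log f_{0}\otimes dr\bigr),
\end{split}
\end{equation}
where
\begin{align*}
P_{r}&=(c-1)\beta(1-\beta)+2\alpha(1-\alpha)-p\gamma(1+\gamma)-\dot\mu,\\
P_{S}&=(c-2)r^{2}/h^{2}-\beta(\mu-1)-\dot\beta,\\
P_{Z}&=\gamma(\mu-1).
\end{align*}

\begin{lemma}\label{lem:neck}
Let $\eta>0$ be sufficiently small in terms of $m$, and put $\gamma=\eta/(4m)$. There are $r_{*}\in(0,\eta^{2}/2)$ and smooth positive functions $h,w$ on $[r_{*},1)$ such that
\begin{enumerate}
\item[(a)] $h=e^{-\eta}r$ and $w=r^{\eta/2}$ for $r\geq\eta^{2}/2$;
\item[(b)] $0<\alpha<1$ and $P_{r},P_{S},P_{Z}\geq\eta/(16m)$ everywhere;
\item[(c)] $h'(r_{*})<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b=\eta/(16m)$. We prescribe $\alpha$ and $\beta$ as $r$ decreases from $\eta^{2}/2$, starting from $(\alpha,\beta)=(\eta/2,1)$ and keeping $|\dot\alpha|,|\dot\beta|\leq\eta/(8m)$. There are three stages.
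\begin{enumerate}
\item Increase $\beta$ from $1$ to $1+b$.
\item Keep $\alpha$ and $\beta$ constant while $\log r$ decreases by an amount $L$, to be chosen.
\item Increase $\alpha$ to $3/4$, and then decrease $\beta$ to $-b$.
\end{enumerate}
Let $r_{*}$ be the radius at the end of the third stage. Then (a) and (c) hold.

Throughout, we have $\beta(1-\beta)\geq-b(1+b)$, $2\alpha(1-\alpha)\geq\eta(1-\eta/2)$ and $|\dot\mu|\leq\eta/4$. Therefore
\[
P_{r}\geq\bigl(-\tfrac1{16}+1-\tfrac14-\tfrac14\bigr)\eta-O(\eta^{2})\geq\eta/4.
\]
At every radius either $\beta\geq1$ or $\alpha=3/4$. As $c\geq3$, this gives $\mu\geq5/4$ and $P_{Z}\geq\gamma/4=\eta/(16m)$.

Before the third stage we have $\beta\geq1$, so $h/r$ does not increase as $r$ decreases. Thus $r/h\geq e^{\eta}$ and
\[
P_{S}\geq(c-2)(1+2\eta)-(1+b)\bigl(c-2+(c-1)b+\eta\bigr)-\frac{\eta}{8m}\geq\eta/2.
\]
The second stage multiplies $r/h$ by $e^{bL}$. The length of the third stage in the variable $\log r$ can be fixed independently of $L$, so this stage changes $r/h$ by a factor bounded independently of $L$. The other terms of $P_{S}$ are bounded in terms of $m$. Hence $P_{S}\geq1$ during the third stage if $L$ is large.
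\end{proof}

Both $h$ and $r^{-\gamma}$ increase in the direction $-\partial_{r}$ at $r=r_{*}$. The hypersurface $\{r=r_{*}\}$ is therefore strictly convex as a boundary of $\{r\geq r_{*}\}$.

\subsection{Insertion of the neck}

\begin{proposition}\label{prop:removal}
Suppose that the $m$-manifold $Y$ is obtained from $Y'$ by attaching finitely many handles of index at least $3$, and let $O\subset Y$ be a neighbourhood of these handles. For every admissible structure on $Y$ there is an admissible structure on $Y'$ which agrees with it outside $O$.
\end{proposition}

\begin{proof}
It suffices to treat one handle, of index $c\geq3$. Let $(g,f)$ be the given structure, and let $Z\cong\D^{p}$, $p=m-c$, be the cocore. The complement of a thin open tubular neighbourhood of $Z$, with corners rounded, is diffeomorphic to $Y'$ by a diffeomorphism which is the identity outside $O$. We construct an admissible structure on this complement.

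\medskip\noindent\textit{Step 1: coordinates.}
After a small isotopy, $Z$ meets $\partial Y$ orthogonally. Let $\sigma$ be the distance from $\partial Z$ within $Z$. Choose an orthonormal frame of the normal bundle of $Z$ which, near $\partial Z$, is parallel in the direction $\partial_{\sigma}$. The normal exponential map identifies a neighbourhood of $Z$ in $O$ with $Z\times\{x\in\R^{c}:|x|\leq r_{0}\}$, where $r_{0}$ is small. Put
\[
r=|x|,\qquad g_{Z}=g|_{Z},\qquad g^{0}=g_{Z}+|dx|^{2},\qquad f_{0}=f|_{Z}.
\]
Then $g-g^{0}$ and $f-f_{0}$ are smooth and vanish along $Z$.

Since $\partial Y$ is totally geodesic, it is given by $\sigma=0$ in these coordinates. Along a radial geodesic in $\partial Y$, the field $\partial_{\sigma}$ is a Jacobi field whose initial value and initial derivative are normal to $\partial Y$. Hence it stays normal to $\partial Y$. Consequently $g$ has the following property:
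\begin{itemize}
\item[$(*)$] along $\sigma=0$, the field $\partial_{\sigma}$ is orthogonal to the boundary, and the $\sigma$-derivatives of the components tangent to the boundary vanish.
\end{itemize}
The tensors $g_{Z}$, $dr^{2}$ and $g_{S}$ also satisfy $(*)$, and $(*)$ is preserved by linear combinations whose coefficients depend only on $r$. Any metric satisfying $(*)$ makes $\{\sigma=0\}$ totally geodesic.

\medskip\noindent\textit{Step 2: the new structure.}
Fix cut-off functions $\zeta$ and $\chi$ with values in $[0,1]$. We take $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$, while $\chi=1$ on $[0,r_{0}/2]$ and $\chi=0$ near $r_{0}$. For small $\eta$ put
\[
\overline g=g^{0}+\zeta(r/\eta^{2})(g-g^{0}),\qquad
\log\overline f=\log f_{0}+\zeta(r/\eta^{2})\log(f/f_{0}).
\]
With $(\widehat g,\widehat f)$ given by Lemma~\ref{lem:neck}, define on $\{r\geq r_{*}\}$
\[
\widetilde g=\overline g+\chi(r)(\widehat g-g^{0}),\qquad
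\log\widetilde f=\log\overline f+\chi(r)\log w.
\]
This pair equals $(g,f)$ near $r=r_{0}$ and equals $(\widehat g,\widehat f)$ for $r\leq\eta^{2}$. We claim that $\Ric_{\widetilde f}(\widetilde g)>0$ if $\eta$ is small. All constants below are independent of $\eta$.

Suppose first that $r\leq\eta^{2}$. After multiplication by $r^{2}$, the first term of \eqref{eq:model} is at least $\frac{\eta}{16m}\widehat g$. Since $r^{-2\gamma}\geq1$, the other two terms then have $\widehat g$-norm $O(r)=O(\eta^{2})$. The claim follows in this region.

Now let $\eta^{2}\leq r\leq r_{0}/2$. Use the coordinates $x$ together with finitely many charts on $Z$. For a metric $G$ and a positive function $u$, the components of $r^{2}\Ric_{u}(G)$ are a fixed smooth function $\Theta$ of the scaled jet
\[
J(G,u)=\bigl(G,\ r\,\partial G,\ r^{2}\partial^{2}G,\ r\,\partial\log u,\ r^{2}\partial^{2}\log u\bigr).
\]
Write
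\[
J(g^{0},f_{0})=J_{0},\qquad J(\overline g,\overline f)=J_{0}+J_{1},\qquad J(\widehat g,\widehat f)=J_{0}+J_{2}.
\]
Then $J(\widetilde g,\widetilde f)=J_{0}+J_{1}+J_{2}$. By Step~1 we have $J_{1}=O(r)$. By Lemma~\ref{lem:neck}(a) we have $J_{2}=O(\eta|\log r|)$, which is uniformly small in this region. Hence
\[
\Theta(J_{0}+J_{1}+J_{2})=\Theta(J_{0}+J_{1})+\Theta(J_{0}+J_{2})-\Theta(J_{0})+O(\eta r|\log r|).
\]
The term $\Theta(J_{0})=r^{2}\Ric_{f_{0}}(g_{Z})$ cancels the contribution of the second term of \eqref{eq:model} to $\Theta(J_{0}+J_{2})$. Also $\alpha+\gamma\leq\eta$ and $\widehat g\geq\frac12g^{0}$ here. We obtain
\[
r^{2}\Ric_{\widetilde f}(\widetilde g)\geq r^{2}\Ric_{\overline f}(\overline g)+\eta\Bigl(\frac{1}{32m}-Cr|\log r|\Bigr)g^{0}.
\]
Choose $r_{1}\leq r_{0}/2$, independently of $\eta$, so that the bracket is at least $1/(64m)$ for $r\leq r_{1}$. For $2\eta^{2}\leq r\leq r_{1}$ the first term on the right is $r^{2}\Ric_{f}(g)>0$. For $\eta^{2}\leq r\leq2\eta^{2}$ it is $O(r)=O(\eta^{2})$. In both cases the sum is positive for small $\eta$.

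Finally, on the fixed compact region $r_{1}\leq r\leq r_{0}$, the pair $(\widetilde g,\widetilde f)$ converges to $(g,f)$ in $C^{2}$ as $\eta\to0$. This proves the claim.

\medskip\noindent\textit{Step 3: the boundary.}
The new face $\{r=r_{*}\}$ is strictly convex. The old face, which is the remaining part of $\partial Y$, is totally geodesic by $(*)$. If $p>0$, the two faces meet at a right angle, and we round the corner as follows.

Multiply $\widetilde g$ by $e^{-2\delta s\theta}$. Here $s$ is the distance to the old face, $\theta\geq0$ is supported near the corner and positive on it, and $\delta>0$ is small. This preserves the positivity of the weighted Ricci tensor and the strict convexity of the new face. On the old face it gives $\II=\delta\theta\,\widetilde g$.

Near the corner the manifold is now $\{u_{1}\leq0,\ u_{2}\leq0\}$, where $u_{1}$ and $u_{2}$ have positive definite Hessians and independent gradients. Replace $\max(u_{1},u_{2})$ by a smooth regularized maximum which is convex and non-decreasing in each variable, and which agrees with the maximum unless $|u_{1}-u_{2}|$ is very small. Its Hessian is bounded below by a convex combination of $\Hess u_{1}$ and $\Hess u_{2}$, so its zero set is strictly convex.

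We have obtained a smooth boundary whose second fundamental form is compactly supported in $O$ and is, at each point, zero or positive definite. Lemma~\ref{lem:boundary}(a) completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We now combine Propositions~\ref{prop:closing} and~\ref{prop:removal} with handle theory and embedding theorems.

\begin{lemma}\label{lem:handles}
Let $m\geq6$, and let $C\subset\s^{m}$ be a domain with simply connected boundary $H$. Then $C$ is obtained from a collar of $H$ by attaching handles of index at least $3$.
\end{lemma}

\begin{proof}
By van Kampen's theorem $C$ is simply connected, and by the Mayer--Vietoris sequence $H_{2}(H)\to H_{2}(C)$ is onto. Thus $(C,H)$ is $2$-connected. By Wall \cite{Wal71}, an $m$-dimensional cobordism which is $l$-connected relative to one end, with $l\leq m-4$, has a handle decomposition on that end without handles of index at most $l$.
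\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
The round metric and $f=1$ form an admissible structure on $\s^{m}$. Since $Y$ is connected and every closed hypersurface separates the sphere, each component of the complement of $Y$ is bounded by a single component of $\partial Y$. By Lemma~\ref{lem:handles}, the sphere is therefore obtained from $Y$ by attaching handles of index at least $3$. Proposition~\ref{prop:removal} gives an admissible structure on $Y$, and Proposition~\ref{prop:closing} gives the required metric.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:skeleton}}]
We use the Stallings--Wall embedding theorem \cite{Wal66}. It states that if $k\leq m-3$ and a finite complex of dimension at most $k$ has a $(2k-m+1)$-connected map to an $m$-manifold, then the complex is homotopy equivalent to a domain in that manifold with handles of index at most $k$.

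Take $m=2k-1$. The constant map $K\to\s^{m}$ is $2$-connected, so we obtain a domain $Y\simeq K$ in $\s^{m}$. Its boundary is simply connected because $m-k\geq3$. Let $\xi$ be a bundle of rank $d+1-m\geq3$ over $Y$, and put $X=\partial D(\xi)$. By Theorem~\ref{thm:main}, $X$ has positive Ricci curvature. The $(d+1)$-manifold $D(\xi)$ has handles of index at most $k$, so $X\to D(\xi)\simeq K$ is $(d-k)$-connected.

The stable tangent bundle of $X$ is the pullback of $\xi$. If $d\geq3k-2$, the rank of $\xi$ is at least $k$, and every stable bundle over $K$ has a representative of this rank.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:bundles}}]
Embed $M$ in $\s^{2n}$ with normal bundle $\nu$. The tubular neighbourhood $Y=D(\nu)$ has simply connected boundary. By obstruction theory, a vector bundle of rank $N+1\geq2n$ over $M$ splits as $\nu\oplus\xi$, where $\xi$ has rank at least $n$. Its sphere bundle is the boundary of the disc bundle of the pullback of $\xi$ to $Y$. Now apply Theorem~\ref{thm:main}.
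\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:rational}}]
If $n=\dim M\leq3$, then $M$ is a point or a homotopy sphere, and the claim is clear. Otherwise choose $j\in\{3,4\}$ so that $n+j$ is even. Lemma~\ref{lem:rational} gives a domain $Y\subset\s^{n+j}$ with simply connected boundary, and a map
\[
(Y,\partial Y)\longrightarrow(M\times\D^{j},\,M\times\s^{j-1})
\]
which is a rational homology equivalence on both spaces. Put $l=N+1-j\geq3$. The manifold $X=\partial(Y\times\D^{l})$ is simply connected, and it has positive Ricci curvature by Theorem~\ref{thm:main}. By the Mayer--Vietoris sequence, the induced map
\[
X\longrightarrow\partial(M\times\D^{j}\times\D^{l})=M\times\s^{N}
\]
is a rational homology equivalence. As both spaces are simply connected, it is a rational homotopy equivalence.
\end{proof}

\section{Open manifolds and bundles with non-vanishing \texorpdfstring{$\Ahat$}{A-hat}-genus}\label{sec:applications}

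In this section we apply Proposition~\ref{prop:removal} infinitely many times to prove Theorem~\ref{thm:open}. We then return to spaces of metrics.

\subsection{Complete metrics on open manifolds}
Each removal forces the $2$-sphere to be smaller relative to the local scale. We compensate by performing the removals far out in a cone, over which the radius of the $2$-sphere grows sublinearly.

\begin{proposition}\label{prop:open}
Let $m\geq6$, and let $Y_{0},Y_{1},\dots\subset\s^{m}$ be domains with simply connected boundaries such that $Y_{i}\subset\operatorname{int}Y_{i+1}$. Put $U=\bigcup_{i}Y_{i}$. Then $U\times\R^{3}$ admits a complete metric of positive Ricci curvature.
\end{proposition}

\begin{proof}
We may assume that $Y_{0}$ is a round disc. Put $C_{i}=\s^{m}\setminus\operatorname{int}Y_{i}$.

\medskip\noindent\textit{The ambient structure.}
Give $\R^{m+1}$ a smooth metric $dr^{2}+h(r)^{2}g_{\s^{m}}$ which has positive sectional curvature for $r<1$ and has $h=\theta(r+r_{0})$ for $r\geq1$, where $0<\theta<1$ and $r_{0}>0$. Let $\chi(r)$ vanish near $0$ and equal $1$ for $r\geq\frac12$, and put $f=(r+r_{0})^{a\chi(r)}$. This pair is admissible for small $a\in(0,1)$. On $r\leq\frac12$ this follows from compactness. On $r\geq\frac12$ the two eigenvalues of $\Ric_{f}$ are
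\[
-m\frac{h''}{h}+\frac{2a(1-a)}{(r+r_{0})^{2}}
\qquad\text{and}\qquad
-\frac{h''}{h}+(m-1)\frac{1-h'^{2}}{h^{2}}-\frac{2ah'}{(r+r_{0})h},
\]
and both are positive for small $a$. After rescaling, the complement of a ball is $[1,\infty)\times\s^{m}$, with $g=dR^{2}+\theta^{2}R^{2}g_{\s^{m}}$ and $f=R^{a}$. Dilations of $R$ multiply $g$ and $f$ by constants.

\medskip\noindent\textit{The submanifold $Y$.}
Put $R_{j}=4^{j}$. Let $\tau(1),\tau(2),\dots$ be an unbounded sequence with $\tau(1)=0$ and $\tau(j+1)-\tau(j)\in\{0,1\}$, to be chosen later. Obtain $Y$ from $\R^{m+1}$ by removing first the pieces $V_{j}$ and then the pieces $L_{j}$, where
\[
V_{j}=[R_{j},2R_{j}]\times C_{\tau(j)},\qquad
L_{j}=[2R_{j},R_{j+1}]\times C_{\tau(j+1)}\qquad(j\geq1).
\]
As usual we take closures and round corners. Thus $Y$ is the ball $\{R\leq R_{1}\}$ together with a region whose slices run through $Y_{0},Y_{1},\dots$ as $R$ increases.

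The boundary $\partial Y$ consists of the disc $C_{0}$ and the pieces $Y_{i+1}\setminus\operatorname{int}Y_{i}$, joined by cylinders, so $\partial Y\cong U$. Take a vector field which crosses the ball from $C_{0}$ to $Y_{0}$ and continues as $\partial_{R}$, tilted slightly inwards along the cylinders. Its flow identifies $Y$ with $U\times[0,\infty)$. Hence $\partial(Y\times\D^{3})\cong U\times\R^{3}$.

\medskip\noindent\textit{The structure on $Y$.}
By Lemma~\ref{lem:handles}, each $C_{i}$ is built on its boundary from handles of index at least $3$. Taking products with an interval, we see that $V_{j}$ consists of handles of index at least $4$, and $L_{j}$ of handles of index at least $3$. Apply Proposition~\ref{prop:removal} in disjoint neighbourhoods of the $V_{j}$, and then in disjoint neighbourhoods of the $L_{j}$. Put $Q_{j}=Y\cap\{R_{j}\leq R\leq R_{j+1}\}$. Apply Lemma~\ref{lem:boundary}(b) to the sets $Q_{j}\cap\partial Y$, first for even $j$ and then for odd $j$. After these four rounds, $Y$ has an admissible structure $(g,f)$ which is prepared along all of $\partial Y$.

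Up to dilation, the input of the $j$-th operation in each round depends only on the values of $\tau$ at indices a bounded distance from $j$. We make all choices once for every possible pattern of these values, and copy them by dilation. Near $Q_{j}$, the rescaled pair $(R_{j}^{-2}g,R_{j}^{-a}f)$ then belongs, up to dilation, to a finite list which depends only on the integer $i=\tau(j)$.

By Remark~\ref{rem:local}, there are therefore numbers $\varepsilon_{i},\ell_{i}>0$, independent of the sequence $\tau$, with two properties. First, the metric $g+F^{2}g_{\s^{2}}$ has positive Ricci curvature over $Q_{j}$ whenever $\varepsilon R_{j}^{a-1}\leq\varepsilon_{\tau(j)}$. Second, every path which crosses $Q_{j}$ from $R=R_{j}$ to $R=R_{j+1}$ has length at least $\ell_{\tau(j)}R_{j}$.

Since $a<1$, we may let $\tau$ increase so slowly that
\[
R_{j}^{a-1}\leq\varepsilon_{\tau(j)}\qquad\text{and}\qquad\ell_{\tau(j)}R_{j}\geq1
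\]
for all large $j$. A single small $\varepsilon$ now gives a $C^{2}$ metric of positive Ricci curvature on all of $\partial(Y\times\D^{3})$. It is complete, because the projection to $Y$ of a divergent path crosses all but finitely many $Q_{j}$. A smooth approximation in the fine $C^{2}$ topology retains both properties.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:open}}]
The homology groups of $K$ are countable, and $H_{k}(K)$ is free. By the homology decomposition we may assume that $K$ has one vertex, no $1$-cells, and countably many other cells, all of dimension at most $k$. Order the cells so that each is attached to earlier ones. This gives finite simply connected subcomplexes $K_{0}\subset K_{1}\subset\cdots$ with union $K$; if $K$ is finite, let the sequence be eventually constant.

Put $m=d-3\geq2k+1$. We construct nested domains $Y_{i}\simeq K_{i}$ in $\s^{m}$ with handles of index at most $k$, starting from a disc. By general position, the attaching map of the next cell is represented by an embedded sphere in $\partial Y_{i}$. The complement of $Y_{i}$ is $(k-1)$-connected and $m>2k$, so this sphere bounds a neatly embedded disc in the complement. Add a tubular neighbourhood of the disc and a collar to obtain $Y_{i+1}$.

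All $\partial Y_{i}$ are simply connected. The equivalences $K_{i}\to Y_{i}$ can be chosen compatibly, so $U=\bigcup_{i}Y_{i}$ is homotopy equivalent to $K$. Proposition~\ref{prop:open} completes the proof.
\end{proof}

\subsection{Ricci-positive fibres of bundles with non-vanishing \texorpdfstring{$\Ahat$}{A-hat}-genus}
We use the following result of Frenck \cite{Fre}. Let $X$ be a closed simply connected spin $d$-manifold with a non-zero rational Pontryagin class, and suppose that
\begin{equation}\label{eq:range}
2\leq l\leq\min\Bigl(\frac{d+2}{3},\frac{d-3}{2}\Bigr),\qquad d+l\equiv0\pmod4.
\end{equation}
Then there is a smooth $X$-bundle over $\s^{l}$ with non-zero $\Ahat$-genus. Moreover, for every $g\in\mathcal{R}^{\Ric>0}(X)$, the group $\pi_{l-1}(\mathcal{R}^{\Ric>0}(X),g)$ contains an element of infinite order.

\begin{corollary}\label{cor:metrics}
Let $K$ be a finite simply connected complex of dimension at most $k$, where $k\geq4$, and suppose that $H^{4i}(K;\Q)\neq0$ for some $i\geq1$. For every $d\geq3k-2$ there is a closed spin $d$-manifold $X$ of positive Ricci curvature, with a $(d-k)$-connected map to $K$, such that for all $l$ satisfying \eqref{eq:range}:
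\begin{enumerate}
\item[(a)] $X$ is the fibre of a smooth bundle over $\s^{l}$ with non-zero $\Ahat$-genus;
\item[(b)] $\pi_{l-1}(\mathcal{R}^{\Ric>0}(X),g)$ contains an element of infinite order for every $g$.
\end{enumerate}
\end{corollary}

\begin{proof}
The Pontryagin character is a rational isomorphism, so $K$ carries a stable vector bundle with a non-zero rational Pontryagin class. Four times this bundle is spin. Realize it by Theorem~\ref{thm:skeleton}. The map $X\to K$ is injective on cohomology, so Frenck's result applies to $X$.
\end{proof}

By Corollary~\ref{cor:bundles}, the same conclusions hold for $X=M\times\s^{N}$ with $N\geq2\dim M-1$, whenever $M$ is closed, simply connected and spin and has a non-zero rational Pontryagin class. The manifold $M$ itself need not admit positive scalar curvature.

\appendix
\section{A rational embedding lemma}\label{sec:appendix}

In this appendix we prove the topological statement used for Theorem~\ref{thm:rational}. The argument is a rational version of Browder's embedding theorem \cite{Bro68}. Homology has rational coefficients unless otherwise indicated.

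\begin{lemma}\label{lem:rational}
Let $M$ be a closed simply connected manifold of dimension $n\geq4$. Let $j\geq3$, and suppose that $m=n+j=2q$ is even. Then there are a domain $Y\subset\s^{m}$ with simply connected boundary and a map $(Y,\partial Y)\to(M\times\D^{j},M\times\s^{j-1})$ which is a rational homology equivalence on both spaces.
\end{lemma}

\begin{proof}
Put $A=M\times\D^{j}$, $E=\partial A$ and $T=E/(M\times\{*\})=\Sigma^{j-1}(M_{+})$. As $T$ is a simply connected suspension, there is a map $\varphi\colon\s^{m-1}\to T$ which is non-zero on $H_{m-1}$. Let $C$ be the mapping cylinder of $E\to T\cup_{\varphi}e^{m}$, and put $P=A\cup_{E}C$. The space $A\cup_{E}T=A/(M\times\{*\})$ is contractible, so $P\simeq\s^{m}$.

The spaces $A$, $C$ and $E$ are simply connected. The pair $(A,E)$ is $2$-connected, and so is $(C,E)$, since $H_{2}(C,E;\mathbb Z)=H_{2}(P,A;\mathbb Z)=0$.

Choose a homotopy equivalence $\Phi\colon\s^{m}\to P$ which is transverse to $E$, and write
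\[
Y=\Phi^{-1}(A),\qquad Y'=\Phi^{-1}(C),\qquad H=\Phi^{-1}(E).
\]
Since $H_{m}(A)=H_{m}(C)=0$, the Mayer--Vietoris map $H_{m}(P)\to H_{m-1}(E)$ is injective. Hence $H\to E$ has non-zero degree.

We modify $\Phi$ by handle exchanges. Suppose that a neatly embedded disc in $(Y,H)$ has null-homotopic image in $(A,E)$. Then a homotopy of $\Phi$ transfers a tubular neighbourhood of the disc from $Y$ to $Y'$. The same holds with the two sides interchanged.

We first make $H$ simply connected. Discs of dimension one or two can always be exchanged, because both target pairs are $2$-connected. Exchanging arcs makes $H$ connected and makes $\pi_{1}(H)$ surject onto $\pi_{1}(Y)$ and $\pi_{1}(Y')$. By van Kampen's theorem, $\pi_{1}(H)$ is then generated by finitely many loops, each of which bounds a disc on one of the two sides. Exchanging these discs kills $\pi_{1}(H)$. Both $Y$ and $Y'$ are now simply connected as well.

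Because the degree is non-zero, $H_{i}(H)\to H_{i}(E)$ is onto. For $0<i<m-1$, the Mayer--Vietoris sequences identify this map with the direct sum of $H_{i}(Y)\to H_{i}(A)$ and $H_{i}(Y')\to H_{i}(C)$. These two maps are therefore onto, and the kernels satisfy
\[
K_{i}(H)=K_{i}(Y)\oplus K_{i}(Y').
\]

Suppose that $2\leq i\leq q-1$ and that $K_{l}(H)=0$ for all $l<i$. By the rational relative Hurewicz theorem,
\[
\pi_{i+1}(E,H)\otimes\Q\cong K_{i}(H),\qquad\pi_{i+1}(A,Y)\otimes\Q\cong K_{i}(Y).
\]
Hence the summand $K_{i}(Y')$ has a basis represented by elements of $\pi_{i+1}(E,H)$ which vanish in $\pi_{i+1}(A,Y)$. These are the boundaries of maps $(\D^{i+1},\s^{i})\to(Y,H)$ with null-homotopic images in $(A,E)$. We may take the discs to be disjointly embedded. This follows from general position if $i+1<q$, and by piping the double points off the boundary if $i+1=q$ \cite[Chapter~4]{Wal99}.

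Exchange these discs. The manifold $H$ stays simply connected. The attaching classes of the new handles of $Y'$ are linearly independent, so the only change in the Betti numbers of $Y'$ occurs in degree $i$, where $K_{i}(Y')$ is killed. By Alexander duality, the Betti numbers of $Y$ change only in degree $m-1-i>i$. Repeating the argument with the sides interchanged gives $K_{l}(H)=0$ for all $l\leq i$.

By induction, $K_{l}(H)=0$ for all $l\leq q-1$. As $H$ and $E$ are closed oriented manifolds of dimension $2q-1$, Poincar\'e duality shows that all their Betti numbers agree. Thus all the kernels vanish, and both $H\to E$ and $Y\to A$ are rational homology equivalences.
\end{proof}

\begin{thebibliography}{KKR21}

\bibitem[BH23]{BH23} C. B\"ar and B. Hanke, \emph{Boundary conditions for scalar curvature}, in: Perspectives in scalar curvature, Vol.~2, World Scientific, 2023.

\bibitem[Bes87]{Bes87} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

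\bibitem[Bro68]{Bro68} W. Browder, \emph{Embedding smooth manifolds}, Proc. Internat. Congr. Math. (Moscow, 1966), Mir, 1968, 712--719.

\bibitem[BNS25]{BNS25} E. Bru\`e, A. Naber and D. Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. 201 (2025), 225--289.

\bibitem[Bur19]{Bur19} B. L. Burdick, \emph{Ricci-positive metrics on connected sums of projective spaces}, Differential Geom. Appl. 62 (2019), 212--233.

\bibitem[Car88]{Car88} R. Carr, \emph{Construction of manifolds of positive scalar curvature}, Trans. Amer. Math. Soc. 307 (1988), 63--74.

\bibitem[CN13]{CN13} T. H. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. 23 (2013), 134--148.

\bibitem[CW17]{CW17} D. Crowley and D. J. Wraith, \emph{Positive Ricci curvature on highly connected manifolds}, J. Differential Geom. 106 (2017), 187--243.

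\bibitem[Fre]{Fre} G. Frenck, \emph{Characteristic numbers of manifold bundles over spheres and positive curvature via block bundles}, with an appendix joint with J. Reinhold, arXiv:2109.10306.

\bibitem[Gro81]{Gro81} M. Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981), 179--195.

\bibitem[GL80]{GL80} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[HH26]{HH26} G. H\"ohn and P. H\"ohn, \emph{The kernel of the $\hat A$-genus in rational spin bordism is generated by Ricci-positive manifolds}, arXiv:2606.19505.

\bibitem[HNW]{HNW} E. Hupp, A. Naber and K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, arXiv:2308.03909.

\bibitem[KW]{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

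\bibitem[KKR21]{KKR21} M. Krannich, A. Kupers and O. Randal-Williams, \emph{An $\mathbb{HP}^{2}$-bundle over $S^{4}$ with nontrivial $\hat A$-genus}, C. R. Math. Acad. Sci. Paris 359 (2021), 149--154.

\bibitem[Lot03]{Lot03} J. Lott, \emph{Some geometric properties of the Bakry--\'Emery--Ricci tensor}, Comment. Math. Helv. 78 (2003), 865--883.

\bibitem[MS26]{MS26} S. Mandal and A. Sarkar, \emph{Relative smooth surgery structure sets of thickenings of the Cayley projective plane and applications}, arXiv:2607.20362.

\bibitem[Men00]{Men00} X. Menguy, \emph{Noncollapsing examples with positive Ricci curvature and infinite topological type}, Geom. Funct. Anal. 10 (2000), 600--627.

\bibitem[Nas79]{Nas79} J. C. Nash, \emph{Positive Ricci curvature on fibre bundles}, J. Differential Geom. 14 (1979), 241--254.

\bibitem[Per97]{Per97} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison geometry, MSRI Publ. 30 (1997), 157--163.

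\bibitem[Rei23]{Rei23} P. Reiser, \emph{Generalized surgery on Riemannian manifolds of positive Ricci curvature}, Trans. Amer. Math. Soc. 376 (2023), 3397--3418.

\bibitem[RT]{RT} P. Reiser and F. Tripaldi, \emph{Surgery and positive Bakry--\'Emery Ricci curvature}, preprint, 2024.

\bibitem[SY89]{SY89} J.-P. Sha and D. Yang, \emph{Examples of manifolds of positive Ricci curvature}, J. Differential Geom. 29 (1989), 95--103.

\bibitem[SY91]{SY91} J.-P. Sha and D. Yang, \emph{Positive Ricci curvature on the connected sums of $S^{n}\times S^{m}$}, J. Differential Geom. 33 (1991), 127--137.

\bibitem[Sto92]{Sto92} S. Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992), 511--540.

\bibitem[Wal66]{Wal66} C. T. C. Wall, \emph{Classification problems in differential topology. IV. Thickenings}, Topology 5 (1966), 73--94.

\bibitem[Wal71]{Wal71} C. T. C. Wall, \emph{Geometrical connectivity. I}, J. London Math. Soc. (2) 3 (1971), 597--604.

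\bibitem[Wal99]{Wal99} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem[Wra98]{Wra98} D. Wraith, \emph{Surgery on Ricci positive manifolds}, J. Reine Angew. Math. 501 (1998), 99--113.

\end{thebibliography}
\end{document}
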